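\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{prob}{Problem}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\Vol{\mathrm{Vol}}
\def\HH{\mathbb{H}^{n+1}}

\title[On Poincar\'e--Einstein manifolds with large Yamabe constant]
{On Poincar\'e--Einstein manifolds with large Yamabe constant at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Does a conformal class whose Yamabe constant is close to that of the round sphere determine its Poincar\'e--Einstein filling? We show that it does, in every dimension and with no assumption on the topology. We also prove that in dimension $n\geq 4$, every metric with $\Ric\geq n-1$ and almost maximal volume is the conformal infinity of exactly one Poincar\'e--Einstein manifold.
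\end{abstract}

\section{Introduction}

A well-known theorem of Graham and Lee \cite{GL91} says that every conformal class on $S^n$ which is $C^{2,\alpha}$-close to the round one has a Poincar\'e--Einstein filling. Throughout, $M$ is a closed connected manifold of dimension $n\geq3$ with a smooth metric $g$. A \emph{filling} of $(M,[g])$ is the interior $X$ of a compact connected manifold with boundary $M$, together with a metric $h$ such that $\Ric_h=-nh$ and, for a boundary defining function $\varrho$, the metric $\varrho^2h$ has a $C^2$ extension inducing $[g]$ on $M$. For general conformal classes, fillings need not be unique \cite{HP83}, and there need not be one on a given manifold $X$ \cite{GH17}.

The natural conformally invariant way to say that $[g]$ is almost round is that its Yamabe constant $Y(M,[g])$ is close to the maximal value $Y_n=n(n-1)|S^n|^{2/n}$. Li, Qing and Shi \cite{LQS17} showed that every filling of such a class has sectional curvature close to $-1$. Their result leaves the following problem open.

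\begin{prob}\label{prob}
Suppose that $Y(M,[g])$ is close to $Y_n$. Is the filling of $(M,[g])$ unique? Does one exist?
\end{prob}

Uniqueness is known for the round sphere \cite{Qing03,DJ10,LQS17} and for some homogeneous metrics on spheres \cite{Li18}. Chang, Ge and Qing \cite{CGQ20} for $n=3$, and Chang, Ge, Jin and Qing \cite{CGJQ24} in higher dimensions, proved it for classes in a small $C^k$-neighborhood of the round one. These proofs go through compactness theorems, which need a priori bounds on a representative of $[g]$. The hypothesis of Problem \ref{prob} gives no such bounds, and it does not even fix the topology of $M$ \cite{Kob87}. Concerning existence, see \cite{Biq00,Lee06} for further perturbative results. Yamabe-positive classes on $S^3$ were recently filled in \cite{MWYZ26}, see also \cite{Lor26}; those methods are specific to four-dimensional fillings.

Our main theorem settles the uniqueness part of Problem \ref{prob}.

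\begin{thm}\label{main}
For every $n\geq3$ there is $\epsilon_0(n)>0$ with the following property. Suppose that $Y(M^n,[g])\geq(1-\epsilon_0)Y_n$, and let $(X,h)$ and $(X',h')$ be two fillings of $(M,[g])$. Then there is an isometry $(X,h)\to(X',h')$ which extends continuously by the identity of $M$.
\end{thm}

\begin{rmk}
We do not assume that $X$ and $X'$ are diffeomorphic. The theorem applies for instance to $S^1\times S^{n-1}$ with a long circle factor \cite{Kob87}. It also shows that every conformal diffeomorphism of $(M,[g])$ extends to an isometry of the filling.
\end{rmk}

We do not prove existence under the Yamabe hypothesis alone. We do obtain it for a class of metrics whose curvature is not bounded from above.

\begin{thm}\label{exist}
For every $n\geq4$ there is $\epsilon_1(n)>0$ with the following property. If $\Ric_g\geq (n-1)g$ and $\Vol(M,g)\geq(1-\epsilon_1)|S^n|$, then $(M,[g])$ has exactly one filling. It is a ball with negative sectional curvature.
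\end{thm}

The proof of Theorem \ref{main} follows the scheme by which Dong and Song \cite{DS26} solved Yau's problem on $3$-manifolds with small mass. There, a weak stability theorem turns a coarse estimate into an almost sharp one, and a continuity argument carries the estimate inward from infinity. Here, each point $z$ of a filling defines a visual measure $m_z$ on $M$; this way of representing points goes back to \cite{BCG95}. Sharpening a computation of \cite{DJ10,LQS17}, we show that the density of $m_z$ gives a subsolution of the Yamabe equation. This forces the Green's function of the conformal Laplacian, which depends only on $(M,[g])$, to look spherical when seen from $z$. We deduce the improvement property: if a visual measure of $X'$ merely overlaps a visual measure of $X$, then it almost equals one. Near infinity the visual measures of the two fillings match, so by continuity they match everywhere. This produces an almost isometry from $X$ to $X'$, which a harmonic map corrects to an isometry. For Theorem \ref{exist}, we build an approximate filling out of the Ricci flow of $g$ and perturb it in a weighted $L^2$-norm of the kind used in \cite{HJ22}.

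\section{Preliminaries}

\subsection{Fillings near infinity}
We start with two known results.

\begin{thm}\label{known}
Let $(X,h)$ be a filling of $(M,[g])$, and let $g$ be any smooth representative.
\begin{itemize}
\item[(1)] \emph{(\cite{CDLS05,FG85})} There is a collar $(0,\lambda_0]\times M\subset X$, given by a map which is $C^1$ up to the boundary and is the identity on $M$, in which
$$h=\lambda^{-2}(d\lambda^2+g_\lambda),\qquad g_\lambda=g-\lambda^2A_g+O(\lambda^3).$$
Here $A_g$ is the Schouten tensor. The error estimate persists under $\lambda\partial_\lambda$ and tangential derivatives.
\item[(2)] \emph{(\cite{Lee95})} If $R_g\geq0$, there is a function $v>0$ on $X$ with $\Delta v=(n+1)v$, $|\nabla v|\leq v$, and $\lambda v\to1$ at infinity.
\end{itemize}
\end{thm}

Set $r=\log(2/\lambda)$. Then $|\nabla r|=1$, and
\begin{equation}\label{hess}
\nabla^2r=(1+O(\lambda^2))(h-dr^2),\qquad \Delta r=n+\tfrac{2R_g}{n-1}e^{-2r}+o(e^{-2r}),
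\end{equation}
the first relation being one of quadratic forms. For a unit vector $\theta\in T_zX$, let $\gamma_\theta$ be the geodesic it generates. Let $\mathcal D_z$ be the closed set of those $\theta$ for which $\gamma_\theta$ is a ray, that is, minimizing on $[0,\infty)$.

\begin{lem}\label{buse}
\begin{itemize}
\item[(1)] The function $d(z,\cdot)-r$ extends continuously to $M$, with a Lipschitz boundary value $b_z$, and $|b_z-b_w|\leq d(z,w)$. The endpoint map $\pi_z:\mathcal D_z\to M$ is continuous and onto. For $\theta\in\mathcal D_z$, $w\in X$ and $T>0$,
\begin{equation}\label{tri}
(b_w-b_z)(\pi_z\theta)\leq d(w,\gamma_\theta(T))-T.
\end{equation}
\item[(2)] For $w=(\lambda,y)$, the quotient of $e^{-b_w(x)}$ by $2\lambda/(\lambda^2+d_g(x,y)^2)$ is bounded above by a constant depending only on $X,h,g$. It tends to $1$ if $\lambda\to0$ while $d_g(x,y)/\lambda$ stays bounded.
\end{itemize}
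\end{lem}

\begin{proof}
Shrink the collar so that the factor in \eqref{hess} lies in $[\frac12,2]$. Along a non-vertical unit speed geodesic in the collar, $(\operatorname{artanh}r')'=1+O(\lambda^2)$. If the geodesic crosses the level $\lambda_1$ with $r'\geq0$, then $\lambda$ decays exponentially from then on and the error term is integrable. Hence
\begin{equation}\label{ode}
1-r'\leq C(\lambda/\lambda_1)^2,
\end{equation}
and the projection of the geodesic to $M$ has speed $O(\lambda^2/\lambda_1)$. Apply this to minimizing geodesics from $z$, with $z\notin\{\lambda<\lambda_1\}$. On $\{\lambda<\lambda_1\}$, the function $d(z,\cdot)-r$ then has $r$-derivative $O((\lambda/\lambda_1)^2)$, and tangential $g$-gradient $O(1/\lambda_1)$. This gives the extension and the properties of $\pi_z$. Inequality \eqref{tri} follows from $b_{\gamma_\theta(T)}(\pi_z\theta)=b_z(\pi_z\theta)-T$.

For (2), the same derivative bound gives $b_w(x)=(d(w,\cdot)-r)(\delta\lambda,x)+O(\delta^2)$ for $0<\delta<1$. As $\lambda\to0$, $(X,h,w)$ converges to the upper half-space, and the limit statement follows. Finally, let $\lambda_*\geq\lambda$ be the largest value of the collar coordinate on a ray from $w$ to $x$, with $\lambda_*=\lambda_0$ if the ray leaves the collar. Since $|\nabla r|=1$, we have $b_w(x)\geq\log(\lambda_*^2/2\lambda)$. The collar coordinate decays exponentially on both sides of its maximum, so $d_g(x,y)\leq C\lambda_*$. This gives the upper bound.
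\end{proof}

\subsection{Large Yamabe constant and visual measures}
Let $p=\frac{2n}{n-2}$, let $dx=\mathrm{dvol}_g/|S^n|$, and let $\sigma$ be the uniform probability measure on $S^n$. We normalize the conformal Laplacian as
$$L=\tfrac1{n(n-1)}\Big(-\tfrac{4(n-1)}{n-2}\Delta_g+R_g\Big).$$
Assume that $Y(M,[g])\geq(1-\epsilon)Y_n$ with $\epsilon<\frac12$. With norms taken for $dx$, this means that
\begin{equation}\label{sob}
(1-\epsilon)\|u\|_p^2\leq\langle u,Lu\rangle\qquad\text{for all }u\in W^{1,2}(M).
\end{equation}
The operator $L^{-1}$ has a positive symmetric kernel $G$ with respect to $dx$. The \emph{visual measure} of a point $z\in X$ is
$$m_z=u_z^p\,dx,\qquad\text{where }u_z=e^{-\frac{n-2}2b_z}.$$
We write $\|\cdot\|$ for the total variation norm of measures. The volume bound in (3) below is due to \cite{LQS17}.

\begin{prop}\label{visual}
For every $z\in X$ the following hold.
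\begin{itemize}
\item[(1)] $Lu_z\leq u_z^{p-1}$ in the sense of distributions.
\item[(2)] There is a measure $\nu_z\leq\sigma$ on $\mathcal D_z$ with $(\pi_z)_\sharp\nu_z=m_z$.
\item[(3)] $(1-\epsilon)^{n/2}\leq m_z(M)\leq1$. Every ball centered at $z$ has at least $(1-\epsilon)^{n/2}$ times the volume of the hyperbolic ball of the same radius.
\item[(4)] $u_z\leq L^{-1}u_z^{p-1}$, and $\|L^{-1}u_z^{p-1}-u_z\|_p\leq C(n)\sqrt\epsilon$.
\end{itemize}
\end{prop}

\begin{proof}
(1) Let $\varphi\leq b_z$ be smooth, with equality at $x$. Let $r_\varphi$ be the function $r$ associated with the representative $e^{-2\varphi}g$, so that $r_\varphi-r\to\varphi$ at infinity. The function $d(z,\cdot)-r_\varphi$ is non-increasing along the gradient lines of $r_\varphi$, and its boundary value is $b_z-\varphi\geq0$. So it is nonnegative near infinity. Along a ray from $z$ to $x$ it is non-decreasing with limit $0$, so it vanishes there. At points far out on this ray, Laplacian comparison gives
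$$\Delta r_\varphi\leq\Delta d(z,\cdot)\leq n\coth r_\varphi=n+2ne^{-2r_\varphi}+o(e^{-2r_\varphi}).$$
By \eqref{hess}, the scalar curvature of $e^{-2\varphi}g$ at $x$ is at most $n(n-1)$. Thus $u_z$ is a continuous viscosity subsolution of the linear equation $Lu=u_z^{p-1}$, and hence a distributional subsolution \cite{Ishii95}.

(2) Divide the volume measure of the shell $\{t\leq d(z,\cdot)\leq t+1\}$ by the volume of the corresponding hyperbolic shell. Push it forward to $S^n\times M$, using the initial vector of the minimizing geodesic from $z$ and the collar projection. The first marginal is at most $\sigma$ by Bishop's inequality. Near infinity we have $d(z,\cdot)=r+b_z+o(1)$ and $h=dr^2+\frac14e^{2r}(g+o(1))$, so the second marginal tends to $e^{-nb_z}dx=m_z$ as $t\to\infty$. By \eqref{ode}, any weak limit is supported on the graph of $\pi_z$. Let $\nu_z$ be the first marginal of such a limit.

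(3) By (2), $m_z(M)\leq1$. By \eqref{sob} and (1),
$$(1-\epsilon)\|u_z\|_p^2\leq\langle u_z,Lu_z\rangle\leq\|u_z\|_p^p=m_z(M),$$
which gives the lower bound. The proof of (2) shows that $m_z(M)$ is the limit of the Bishop--Gromov volume ratio, and this ratio is non-increasing.

(4) Write $u=u_z$ and $\tilde u=L^{-1}u^{p-1}$. Then $u\leq\tilde u$ because $G>0$. We have $\langle\tilde u,L\tilde u\rangle\leq\|\tilde u\|_p$, so $\langle\tilde u,L\tilde u\rangle\leq(1-\epsilon)^{-1}$ by \eqref{sob}. Therefore
$$\langle\tilde u-u,L(\tilde u-u)\rangle\leq(1-\epsilon)^{-1}-2m_z(M)+m_z(M)\leq C\epsilon,$$
and we apply \eqref{sob} once more.
\end{proof}

\begin{defn}
A sequence of complete manifolds $(X_i,h_i)$ is \emph{almost hyperbolic} if $(X_i,h_i,z_i)$ converges smoothly to $\HH$ for every choice of base points $z_i$.
\end{defn}

By (3), Anderson's $\epsilon$-regularity theorem \cite{And90} and the equality case of the Bishop--Gromov inequality, fillings of classes with $Y(M_i,[g_i])\to Y_n$ form an almost hyperbolic sequence.

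\subsection{The gauged Einstein equation}
Write $E(h)=\Ric_h+nh$. For $\hat h=h+k$, let $W$ be the DeTurck field $W^c=\hat h^{ab}(\hat\Gamma^c_{ab}-\Gamma^c_{ab})$. It vanishes exactly when the identity $(X,\hat h)\to(X,h)$ is harmonic. Recall (see \cite{GL91}) that
\begin{equation}\label{gauge}
2E(\hat h)-\mathcal L_W\hat h=2E(h)+Jk+Q(k),\qquad Jk=\nabla^*\nabla k-2\mathring Rk+E(h)*k,
\end{equation}
where $Q(k)$ is a sum of terms $k*\nabla^2k$, $\nabla k*\nabla k$ and $k*k*\Rm$, with coefficients smooth in $k$. On $\HH$ we have $\mathring Rk=k-(\operatorname{tr}k)h$. Along an almost hyperbolic sequence, it follows that pointwise
\begin{equation}\label{alg}
\langle Jk,k\rangle\geq\langle\nabla^*\nabla k,k\rangle-(2+o(1))|k|^2.
\end{equation}
Let $|k|_{j,w}$ be the $C^{j,1/2}$-norm of $k$ on $B(w,1)$. For a weight $\phi>0$, set $\|k\|_{j,\phi}=\sup_w|k|_{j,w}/\phi(w)$.

\begin{lem}\label{barrier}
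Let $(X_i,h_i)$ be almost hyperbolic. Let $v>0$ be a smooth proper function on $X_i$ with $|\nabla v|\leq v$ and $\Delta v\geq(n+1-o(1))v$. Let $\phi=v^{-s}$, where $s(n-s)>2$. For large $i$, the estimate
$$\|k\|_{2,\phi}\leq C(n,s)\|Jk\|_{0,\phi}$$
holds whenever $|k|=o(\phi)$ at infinity. Moreover, if $\|f\|_{0,\phi}<\infty$, then $Jk=f$ has a solution satisfying this estimate.
\end{lem}

\begin{proof}
We compute $-\Delta\phi\geq(s(n-s)-o(1))\phi$. By \eqref{alg} and Kato's inequality, at a positive maximum of $|k|/\phi$ we have
$$(s(n-s)-o(1))|k|\leq-\Delta|k|\leq(2+o(1))|k|+|Jk|.$$
This bounds $|k|/\phi$, and Schauder estimates give the rest. The same bound holds for the Dirichlet problem on compact domains. That problem is therefore solvable, and we pass to the limit along an exhaustion.
\end{proof}

\section{Matching of visual measures}

In this section $Y(M_i,[g_i])\to Y_n$, and $X_i$, $X_i'$ are fillings of $(M_i,[g_i])$. Objects attached to $X'_i$ carry a prime. We often drop the index $i$, and $o(1)$ refers to $i\to\infty$.

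Fix points $z_i\in X_i$, and identify $T_{z_i}X_i$ with $T_o\HH$. Through the exponential maps, every $w\in\HH$ determines points $w_i\in X_i$. We regard functions on $M_i$ as functions on $\mathcal D_{z_i}\subset S^n$ by composing with $\pi_{z_i}$. By Proposition \ref{visual}, $\nu_i:=\nu_{z_i}=\rho_i\sigma$ with $\rho_i\leq1$ and $\rho_i\to1$ in $L^1(\sigma)$.

In $\HH$, let $B_w(\theta)=\lim_{T\to\infty}(d(w,\gamma_\theta(T))-T)$, and let $P_w=e^{-nB_w}$ be the Poisson kernel. Define $D$ by $D(d(o,w))=\|P_w\sigma-\sigma\|$. This continuous function increases strictly from $0$ to $2$.

\begin{lem}\label{poisson}
Uniformly for $w$ in compact sets, $b_{w_i}-b_{z_i}\leq B_w+o(1)$ on $\mathcal D_{z_i}$, and
$$\int\big|(u_{w_i}/u_{z_i})^p-P_w\big|\,d\nu_i\to0.$$
In particular $\|m_{w_i}-m_{z_i}\|\to D(d(o,w))$.
\end{lem}

\begin{proof}
For the first claim, let $i\to\infty$ and then $T\to\infty$ in \eqref{tri}. Thus $(u_{w_i}/u_{z_i})^p\geq P_w-o(1)$. The $\nu_i$-integral of the left side is $m_{w_i}(M_i)\leq1$, while that of $P_w$ tends to $1$. The second claim follows.
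\end{proof}

Next we compare the Green's function with that of the sphere. Set
$$K_i(x,y)=\frac{G(x,y)}{u_{z_i}(x)u_{z_i}(y)}.$$
Let $K(\theta,\theta')=c_n|\theta-\theta'|^{2-n}$ be the kernel of $L^{-1}$ on the round sphere. It satisfies $\int K(\theta,\cdot)\,d\sigma=1$.

\begin{lem}\label{green}
For every $\delta>0$, we have $K_i(\theta,\theta')\geq K(\theta,\theta')-o(1)$ uniformly over all $\theta,\theta'\in\mathcal D_{z_i}$ with $|\theta-\theta'|\geq\delta$.
\end{lem}

\begin{proof}
Fix $i$ for the moment. Let $x$ and $y$ be the endpoints of $\theta$ and $\theta'$. We may assume $x\neq y$, since otherwise $K_i=\infty$. Let $\gamma=\gamma_{\theta'}$ and $w=\gamma(t)$, and let $\lambda$ be the collar coordinate of $w$. As $t\to\infty$, we have $\lambda=2e^{b_z(y)-t}(1+o(1))$. By Lemma \ref{buse}(2), the measures $\lambda^{-\frac{n-2}2}u_w^{p-1}dx$ converge to $\kappa_n\delta_y$ for a dimensional constant $\kappa_n$, and their densities tend to $0$ uniformly away from $y$. So the inequality $u_w\leq L^{-1}u_w^{p-1}$ gives
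$$\limsup_{t\to\infty}\lambda^{-\frac{n-2}2}u_w(x)\leq\kappa_nG(x,y).$$
On the other hand, $b_w(x)\leq t-T+b_{\gamma(T)}(x)$ for $T\leq t$. Hence
$$\kappa_nK_i(x,y)\geq\Big(\tfrac12\exp\big(T-(b_{\gamma(T)}-b_z)(x)\big)\Big)^{\frac{n-2}2}.$$
Now let $i\to\infty$, using Lemma \ref{poisson}, and then let $T\to\infty$. In $\HH$ we have $e^{B_{\gamma(T)}(\theta)-T}\to|\theta-\theta'|^2/4$. So the right side is asymptotically at least $(2/|\theta-\theta'|^2)^{\frac{n-2}2}$. This equals $\kappa_nK(\theta,\theta')$, because for $X=\HH$ every step is an equality in the limit.
\end{proof}

We can now prove the key improvement property.

\begin{prop}\label{improve}
Let $z_i\in X_i$ and $z_i'\in X_i'$ satisfy $\limsup\|m_{z_i}-m'_{z'_i}\|<2$. Then along a subsequence there is $w\in\HH$ such that $\|m_{w_i}-m'_{z_i'}\|\to0$.
\end{prop}

\begin{proof}
Let $U_i=u'_{z_i'}/u_{z_i}$, so that $\int U_i^p\,d\nu_i\leq1$. Apply Proposition \ref{visual}(4) to $z_i\in X_i$ and to $z_i'\in X_i'$. The operator $L$ is the same for both fillings, so
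\begin{equation}\label{two}
\int K_i(\cdot,\theta')\,d\nu_i(\theta')-1\to0,\qquad
\int K_i(\cdot,\theta')U_i^{p-1}(\theta')\,d\nu_i(\theta')-U_i\to0
\end{equation}
in the norm of $L^p(\nu_i)$.

Write $K_i=K_i^-+S_i$ with $K_i^-=\min(K_i,K)$, so that $S_i\geq0$. Extend $K_i^-$ by $K$ and $U_i$ by $0$ where they are not defined. By Lemma \ref{green},
\begin{equation}\label{kminus}
\sup_\theta\int(K-K_i^-)(\theta,\cdot)\,d\sigma\to0.
\end{equation}
Hence $\int K_i^-(\theta,\cdot)\,d\nu_i\to1$ uniformly in $\theta$. The first limit in \eqref{two} then shows that $\int S_i(\cdot,\theta')\,d\nu_i(\theta')\to0$ in $L^p(\nu_i)$. As $S_i$ is symmetric, H\"older's inequality gives
\begin{equation}\label{rem}
\iint S_i(\theta,\theta')U_i^{p-1}(\theta')\,d\nu_i\,d\nu_i\to0.
\end{equation}

The functions $f_i=\rho_iU_i^{p-1}$ are bounded in $L^{p/(p-1)}(\sigma)$. Along a subsequence they converge weakly to some $f\geq0$. Set $U=\int K(\cdot,\theta')f(\theta')\,d\sigma$. The operator with kernel $K$ is compact from $L^{p/(p-1)}$ to $L^1$. So \eqref{kminus}, \eqref{rem} and the second limit in \eqref{two} give $\int|U_i-U|\,d\nu_i\to0$. Since $\rho_i\to1$ in measure, $f_i\to U^{p-1}$ in measure, and therefore $f=U^{p-1}$.

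Thus $U\in W^{1,2}(S^n)$ is a nonnegative solution of $LU=U^{p-1}$ on the round sphere. It is not zero, because by hypothesis
$$2\int\min(1,U_i^p)\,d\nu_i=m_{z_i}(M_i)+m'_{z_i'}(M_i)-\|m_{z_i}-m'_{z_i'}\|$$
stays bounded away from $0$. By the theorems of Trudinger \cite{Tru68} and Obata \cite{Oba71}, $U^p=P_w$ for some $w\in\HH$. Now $\rho_iU_i^p\to P_w$ in measure and $\int\rho_iU_i^p\,d\sigma\leq1=\int P_w\,d\sigma$, so the convergence holds in $L^1(\sigma)$. Together with Lemma \ref{poisson}, this gives
$$\|m'_{z_i'}-m_{w_i}\|=\int\big|U_i^p-(u_{w_i}/u_{z_i})^p\big|\,d\nu_i\to0.\qedhere$$
\end{proof}

Arguing by contradiction, we deduce from Proposition \ref{improve} and Lemma \ref{poisson} that there are positive numbers $\eta_i\to0$ and a constant $C_0(n)$ such that, for large $i$ and all $z\in X_i$, $z'\in X_i'$:
\begin{equation}\label{ifthen}
\text{if }\|m_z-m'_{z'}\|\leq1,\text{ then }\|m_w-m'_{z'}\|\leq\eta_i\text{ for some }w\in B(z,C_0).
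\end{equation}
We may assume that this also holds for the pairs $(X_i',X_i)$, $(X_i,X_i)$ and $(X'_i,X'_i)$ in place of $(X_i,X_i')$.

Let $f_0$ be the map $(\lambda,y)\mapsto(\lambda,y)$ from a collar of $X_i$ to a collar of $X_i'$. For fixed $i$, Lemma \ref{buse}(2) shows that $m_{(\lambda,y)}$ is asymptotic in total variation, as $\lambda\to0$, to the measure
\begin{equation}\label{small}
\Big(\frac{2\lambda}{\lambda^2+d_g(\cdot,y)^2}\Big)^ndx.
\end{equation}
This measure depends only on $g$, so $\|m_z-m'_{f_0(z)}\|\to0$ as $z\to\infty$. A continuity argument now spreads this matching over all of $X_i$.

\begin{lem}\label{cont}
\begin{itemize}
\item[(1)] For large $i$ and every $z\in X_i$, there is $z'\in X_i'$ with $\|m_z-m'_{z'}\|\leq\eta_i$.
\item[(2)] $\sup_{z,w\in X_i}\big|\,\|m_z-m_w\|-D(d(z,w))\big|\to0$, and likewise for $X'_i$.
\end{itemize}
\end{lem}

\begin{proof}
Since $|b_z-b_w|\leq d(z,w)$, we have $\|m_z-m_w\|\leq e^{nd(z,w)}-1$. Fix $c>0$ with $e^{nc}-1+\frac12D(1)\leq1$.

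(1) Let $\mathcal A$ be the set of points $z$ for which the claim holds. It contains all points near infinity. By \eqref{ifthen} for the pair $(X_i',X_i)$, if $z\in\mathcal A$ then $B(z,c)\subset\mathcal A$. As $X_i$ is connected, $\mathcal A=X_i$.

(2) Let $\mathcal B$ be the set of $z\in X_i$ for which there is $w$ with $d(z,w)\geq1$ and $\|m_z-m_w\|\leq\frac12D(1)$. We claim that $\mathcal B$ is empty for large $i$.

Let $z\in\mathcal B$, with $w$ as above. By Lemma \ref{poisson}, $d(z,w)\geq C_0+c+1$ when $i$ is large. If $d(z,z_1)<c$, then $\|m_w-m_{z_1}\|\leq1$. So \eqref{ifthen} provides $w_1\in B(w,C_0)$ with $\|m_{w_1}-m_{z_1}\|\leq\eta_i$, and $z_1\in\mathcal B$. Thus $\mathcal B$ is either empty or equal to $X_i$.

In the second case, fix $i$ and let $z\to\infty$. Then $m_z$ concentrates, so the corresponding points $w$ tend to infinity as well. Two measures of the form \eqref{small} become mutually singular unless their scales are comparable and their centers are within a bounded multiple of that scale. Hence $d(z,w)$ stays bounded. Rescaling to the upper half-space, we see that $\|m_z-m_w\|-D(d(z,w))\to0$. This contradicts the definition of $\mathcal B$, and the claim is proved.

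For pairs at bounded distance, (2) is Lemma \ref{poisson}. Suppose that $d(z_i,y_i)\to\infty$ while $\|m_{z_i}-m_{y_i}\|$ stays away from $2$. Proposition \ref{improve} gives points $w_i$ at bounded distance from $z_i$ with $\|m_{w_i}-m_{y_i}\|\to0$. Then $w_i\in\mathcal B$ for large $i$, which is impossible.
\end{proof}

\begin{cor}\label{diffeo}
For large $i$ there is a diffeomorphism $f:X_i\to X_i'$, equal to $f_0$ outside a compact set, such that $\|f^*h_i'-h_i\|_{C^4(X_i)}\to0$.
\end{cor}

\begin{proof}
By Lemma \ref{cont}(1), there is a Borel map $f_1:X_i\to X_i'$, equal to $f_0$ outside a compact set, with $\|m_z-m'_{f_1(z)}\|\leq2\eta_i$ for all $z$. By Lemma \ref{cont}(2),
$$D\big(d(f_1(z),f_1(w))\big)-D(d(z,w))\to0$$
uniformly. So, based at any sequence of points, $f_1$ subconverges to an isometry of $\HH$.

Fix a smooth bump function $\chi\geq0$, supported in $[0,1)$ and equal to $1$ near $0$. Let $f_2(z)$ be the center of mass \cite{Kar77}, in the convex ball $B(f_1(z),3)$, of the image under $f_1$ of the measure $\chi(d(z,w))\,\mathrm{dvol}(w)$. By the implicit function theorem, $f_2$ is smooth with uniformly bounded derivatives. Based at any sequence of points, it subconverges smoothly to the same isometry as $f_1$, since this construction fixes the isometries of $\HH$.

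Far out in the collar, $f_1=f_0$, and $f_0^*h'-h$ is as small as we like with its derivatives by Theorem \ref{known}. There we interpolate between $f_2$ and $f_0$ along short geodesics, over an interval of length one in $r$. The resulting map $f$ satisfies $\|f^*h_i'-h_i\|_{C^4}\to0$. It is a proper local diffeomorphism, hence a covering. A point near infinity in $X_i'$ has only one preimage, so $f$ is a diffeomorphism.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to prove the conclusion for large $i$, for every sequence as in the previous section. Choose the representatives with $R_{g_i}>0$, and let $v$ be the function on $X_i$ given by Theorem \ref{known}(2). Let $\tilde h=f^*h'$, with $f$ as in Corollary \ref{diffeo}. Then $\tilde h$ is Einstein, and $\delta_i:=\|\tilde h-h\|_{C^4}+1/i\to0$. By Theorem \ref{known}(1), $\tilde h-h$ and its derivatives are $O(v^{-2})$, with a constant that may depend on $i$. So if $\tau=\tau_i$ is large enough, the weight
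$$\varpi=(1+v/\tau)^{-2}$$
satisfies $\|\tilde h-h\|_{3,\varpi}\leq C\delta_i$. Here and below, $C$ depends only on $n$.

We first put $\tilde h$ in harmonic gauge. With $y=v/(\tau+v)\in(0,1)$, we have $|\nabla\log\varpi|\leq2$ and
$$\Delta\varpi\leq\big(-2(n+1)y+6y^2\big)\varpi\leq0.$$
By the maximum principle on an exhaustion and Schauder estimates, the operator $\nabla^*\nabla+n$ on vector fields has a right inverse which is bounded, uniformly in $i$, from $\|\cdot\|_{1,\varpi}$ to $\|\cdot\|_{3,\varpi}$. For a small vector field $V$, consider the map $\psi=\exp V:(X,\tilde h)\to(X,h)$. Its tension field, parallel translated back along the geodesics $t\mapsto \exp tV$, equals
$$\mathcal T_0-(\nabla^*\nabla+n)V+\mathcal N(V).$$
Here $\|\mathcal T_0\|_{1,\varpi}\leq C\delta_i$ and $\mathcal N(0)=0$. Since $\varpi\leq1$, on the ball $\|V\|_{3,\varpi}\leq a$ the map $\mathcal N$ has Lipschitz constant at most $C(\delta_i+a)$. The contraction principle therefore gives a harmonic map $\psi$ with $\|V\|_{3,\varpi}\leq C\delta_i$. It is a diffeomorphism, and it extends by the identity of $M$.

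Write $\psi_*\tilde h=h+k$. Then $\|k\|_{2,\varpi}\leq C\delta_i$. Both $h$ and $h+k$ are Einstein, and the identity $(X,h+k)\to(X,h)$ is harmonic. So \eqref{gauge} reads $Jk=-Q(k)$. We apply Lemma \ref{barrier} with $\phi=v^{-3/2}$. This is allowed, because $\frac32(n-\frac32)\geq\frac94$ and $k=O(v^{-2})$. We get
$$\|k\|_{2,\phi}\leq C\|Q(k)\|_{0,\phi}\leq C\delta_i\|k\|_{2,\phi}<\infty.$$
Hence $k=0$ for large $i$, and $f\circ\psi^{-1}$ is the desired isometry.
\end{proof}

\section{Existence under almost maximal volume}

Let $n\geq4$, and let $(M_i,g_i)$ satisfy $\Ric\geq n-1$ and $\omega_i:=\Vol(g_i)/|S^n|\to1$. Let $g_S$ be the round metric. By the L\'evy--Gromov inequality, symmetrization onto $S^n$ does not increase the Dirichlet integral for the normalized measures \cite{BM82}. Since $R_{g_i}\geq n(n-1)$, it follows that
\begin{equation}\label{sym}
Y(M_i,[g_i])\geq\omega_i^{2/n}Y_n,\qquad \mu(g_i,\tau)\geq\mu(g_S,\tau)+\log\omega_i\quad\text{for all }\tau>0.
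\end{equation}
The first inequality is due to Ilias \cite{Ili83}. In the second, $\mu$ is Perelman's entropy \cite{Per02}, and we write $\boldsymbol\nu=\inf_\tau\mu(\cdot,\tau)$. In view of Theorem \ref{main}, it remains to construct a filling for large $i$.

\begin{lem}\label{flow}
There is $t_1\in(0,\frac1{4(n-1)})$ such that for large $i$ the Ricci flow $g_i(t)$ starting at $g_i$ exists on $[0,t_1]$ with $|\Rm|\leq C/t$. Moreover:
\begin{itemize}
\item[(1)] if $t_i\to0$, then $t_i^{-1}g_i(t_it)$ converges smoothly for $t>0$ to the static flow on $\mathbb R^n$, at any base points;
\item[(2)] up to diffeomorphisms, $g_i(t)$ converges smoothly to $(1-2(n-1)t)g_S$ for $t\in(0,t_1]$.
\end{itemize}
\end{lem}

\begin{proof}
By the L\'evy--Gromov inequality, Perelman's pseudolocality theorem \cite{Per02} applies. For every $\alpha>0$, it gives existence with $|\Rm|\leq\alpha/t+C_\alpha$ on an interval $(0,t_\alpha]$, for all large $i$. By \eqref{sym} and monotonicity,
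\begin{equation}\label{mono}
\mu(g_i(t),\tau)\geq\mu(g_S,\tau+t)+\log\omega_i.
\end{equation}
In particular the flows are noncollapsed. Since $\mu(g_S,\tau)\to0$ as $\tau\to0$, any limit in (1) is flat and has nonnegative entropy at all scales. So it is $\mathbb R^n$.

The volumes are bounded, so the flows subconverge on $(0,t_1]$ to a flow $g_\infty(t)$ on a closed manifold. Ma and Wang \cite{MW23} proved that if a closed manifold has the volume of $S^n$ and the negative part of $\Ric-(n-1)g$ is small enough in $L^q$, for some fixed $q>n/2$, then its normalized Ricci flow converges to the round sphere. This applies to a rescaling of $g_i$, so $\boldsymbol\nu(g_i(t))\leq\boldsymbol\nu(g_S)$ by monotonicity. With \eqref{mono}, we find that $\boldsymbol\nu(g_\infty(t))=\boldsymbol\nu(g_S)$ for all $t$.

Hence $g_\infty(t)$ is a gradient shrinking soliton, $\Ric+\nabla^2F=g_\infty(t)/2\tau$, with $\mu(g_\infty(t),\tau)=\boldsymbol\nu(g_S)$. By \eqref{mono}, $\tau+t$ minimizes $\mu(g_S,\cdot)$, so $\tau+t=\frac1{2(n-1)}$. The maximum principle gives $R\geq\frac{n(n-1)}{1-2(n-1)t}=\frac n{2\tau}$. Therefore $\Delta F\leq0$, and $g_\infty(t)$ is Einstein. It has the entropy, and hence the volume, of the round sphere with the same Einstein constant. By Bishop's theorem it is round.
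\end{proof}

Identify $M_i$ with $S^n$ as in (2), and drop the index. On the ball, with polar coordinates around the center $o$, set
$$h_0=dr^2+\sinh^2r\;\gamma_r,\qquad t=\lambda^2=4e^{-2r}.$$
Here $\gamma_r=g(t)/(1-2(n-1)t)$ for $t\leq t_1/2$, and $\gamma_r=g_S$ for $t\geq t_1$. In between, we interpolate with a fixed cutoff function. Then $h_0$ is smoothly conformally compact with conformal infinity $[g]$. By Lemma \ref{flow}, these metrics form an almost hyperbolic sequence. In particular, for large $i$ they are Hadamard metrics with curvature tending to $-1$.

For $t\leq t_1/2$, define the functions
$$\Theta=tR_{g(t)}\in[n(n-1)\lambda^2,\,C],\qquad\mathcal R=t|\Ric_{g(t)}|.$$
Write $h_0=\lambda^{-2}(d\lambda^2+\hat g_\lambda)$. By the Gauss, Codazzi and Riccati equations, $|E(h_0)|$ is bounded by a constant times
$$\lambda^2|\Ric_{\hat g}|+\lambda|\partial_\lambda\hat g|+\lambda^2\big(|\partial_\lambda^2\hat g|+|\nabla\partial_\lambda\hat g|+|\partial_\lambda\hat g|^2\big),$$
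and there are similar bounds for its derivatives. Up to $O(\lambda^2)$, these terms are controlled by $\Ric_{g(t)}$ and its derivatives, which solve a linear parabolic equation. Interior estimates thus give, outside a fixed ball around $o$,
\begin{equation}\label{err}
|E(h_0)|^2_{0,w}\leq C\int_{B(w,2)}(\mathcal R^2+\Theta)\,\mathrm{dvol}_{h_0}.
\end{equation}

The next estimate says that this error decays exponentially on average, as seen from any point.

\begin{lem}\label{decay}
Let $\beta_1=n-\frac74$. For large $i$ and every point $z$,
$$\int_{\{t\leq t_1/4\}}e^{-\beta_1d(z,\cdot)}(\mathcal R^2+\Theta)\,\mathrm{dvol}_{h_0}\leq C(n).$$
\end{lem}

\begin{proof}
The equation $\partial_tR=\Delta R+2|\Ric|^2$ can be written as
$$-\partial_r\Theta=2\Theta+2c(r)\Delta_r\Theta+4\mathcal R^2.$$
Here $\Delta_r$ is the intrinsic Laplacian of the level sets of $r$, and $c(r)$ is bounded. Let $d=d(z,\cdot)$ and $\varpi=(\cosh d)^{-\beta_1}$. Let $\chi(r)$ be a cutoff function equal to $0$ for $t\geq t_1/2$ and to $1$ for $t\leq t_1/4$. Multiply by $\chi\varpi$ and integrate by parts. There is no boundary term at infinity, because $\Theta=O(\lambda^2)$ for fixed $i$ and $\beta_1+2>n$. We obtain
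\begin{equation}\label{parts}
4\int\chi\varpi\mathcal R^2+\int\chi\Theta\,\Lambda=\int\chi'\Theta\varpi\leq C,
\qquad\Lambda=2\varpi+2c\Delta_r\varpi-\partial_r\varpi-\varpi\Delta r.
\end{equation}
By Hessian comparison, $|\Lambda|\leq C\varpi$ on the support of $\chi$. Where $d$ and $r$ are large and $\langle\nabla d,\nabla r\rangle$ is close to $1$, we also have that $\Delta r$ is close to $n$, that $\partial_r\varpi/\varpi$ is close to $-\beta_1$, and that $\Delta_r\varpi/\varpi$ is close to $0$. Since $2+\beta_1-n=\frac14$, there are constants $C_1,\eta>0$ such that for large $i$ we have $\Lambda\geq\varpi/8$ outside the set
$$Z=\{d\leq C_1\}\cup\{r\leq C_1\}\cup\{\langle\nabla d,\nabla r\rangle\leq1-\eta\}.$$

It remains to show that $\int_Z\varpi\leq C$. The first two sets have bounded volume. Along geodesics, $r''\geq(1-o(1))(1-r'^2)$. So if the geodesic from $z$ to $w$ arrives with $r'\leq1-\eta$, it must leave $z$ within an angle $Ce^{-(1-o(1))d(w)}$ of the direction of $o$. The volume element in polar coordinates at $z$ is at most $Ce^{(n+o(1))d}$. Hence the third set meets the sphere of radius $d$ around $z$ in an area at most $Ce^{o(1)d}$. This gives $\int_Z\varpi\leq C$. Since $0\leq\Theta\leq C$, the lemma follows from \eqref{parts}.
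\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
We first improve the decay of the error at infinity. Using a cutoff function of $\lambda/\lambda_*$, replace $\hat g_\lambda$ by $g-\lambda^2A_g$ for $\lambda\leq\lambda_*$, and call the new metric $h_1$. Then $|E(h_1)|_{0,w}=O(\lambda^3)$ for fixed $i$ \cite{FG85}. The modification is supported in $\{\lambda\leq2\lambda_*\}$, and it is $O(\lambda^2)$ with all derivatives, for fixed $i$. So we can choose $\lambda_*=\lambda_*(i)$ so small that the metrics $h_1$ are still almost hyperbolic, are $(1+o(1))$-bilipschitz to $h_0$, and satisfy \eqref{err}. Here we use that $\lambda^2\leq\Theta$.

From now on all quantities refer to $h_1$. Let $\beta=n-\frac32$, and set
$$[k]_j=\sup_z\Big(\int e^{-\beta d(z,w)}|k|_{j,w}^2\,dw\Big)^{1/2}.$$
This norm controls the uniform $C^{j,1/2}$-norm. We have $\beta>\beta_1$ and $\sup_w|E(h_1)|_{0,w}\to0$. So \eqref{err} and Lemma \ref{decay} imply that
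\begin{equation}\label{smallerr}
[E(h_1)]_0\to0.
\end{equation}

Lemma \ref{barrier} applies with $v=\cosh r$ and $\phi=v^{-5/2}$, since $\frac52(n-\frac52)>2$. We claim that for large $i$,
\begin{equation}\label{agmon}
[k]_2\leq C[Jk]_0\qquad\text{whenever }\|k\|_{2,\phi}<\infty.
\end{equation}
By McKean's theorem \cite{McK70}, the bottom of the spectrum of $-\Delta$ is at least $n^2/4-o(1)$. Let $\zeta=e^{-\beta d(z,\cdot)/2}$. By \eqref{alg} and Kato's inequality,
$$\int\zeta^2\langle Jk,k\rangle\geq\int\big(|\nabla(\zeta k)|^2-|\nabla\zeta|^2|k|^2-(2+o(1))\zeta^2|k|^2\big)
\geq\Big(\frac{n^2-\beta^2}4-2-o(1)\Big)\int\zeta^2|k|^2.$$
All these integrals converge, because $\beta+5>n$. The constant $\frac{n^2-\beta^2}{4}-2$ is positive for $n\geq4$. Thus $\|\zeta k\|_{L^2}\leq C\|\zeta Jk\|_{L^2}$, and local Schauder estimates give \eqref{agmon}. In particular, the solution provided by Lemma \ref{barrier} is unique; we denote it by $J^{-1}f$.

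Now iterate $k\mapsto-J^{-1}(2E(h_1)+Q(k))$, starting from $k=0$. By \eqref{smallerr} and \eqref{agmon}, the iterates stay in a ball $[k]_2\leq o(1)$, on which the map is a contraction. On this ball $\|Q(k)\|_{0,\phi}\leq o(1)\|k\|_{2,\phi}$. Since $\|E(h_1)\|_{0,\phi}<\infty$, the iterates also stay bounded for $\|\cdot\|_{2,\phi}$. Their limit $k$ is small in $C^{2,1/2}$ and satisfies $\|k\|_{2,\phi}<\infty$.

By \eqref{gauge}, the metric $h=h_1+k$ satisfies $2E(h)=\mathcal L_Wh$. It is smooth by elliptic regularity, and it has negative curvature. The Bianchi identity gives $\nabla^*\nabla W=\Ric_h(W)$. Since $W\to0$ at infinity, the maximum principle shows that $W=0$, as in \cite{GL91}. So $h$ is Einstein. Finally, $k$ and its first two derivatives are $O(\lambda^{5/2})$. Hence $\lambda^2h$ extends as a $C^2$ metric inducing $g$, and $h$ is a filling of $(M,[g])$ on the ball.
\end{proof}

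\begin{thebibliography}{MWYZ26}

\bibitem[And90]{And90} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem[BM82]{BM82} P. B\'erard and D. Meyer, \emph{In\'egalit\'es isop\'erim\'etriques et applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982).

\bibitem[BCG95]{BCG95} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem[Biq00]{Biq00} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

\bibitem[CGJQ24]{CGJQ24} S.-Y. A. Chang, Y. Ge, X. Jin and J. Qing, \emph{Perturbation compactness and uniqueness for a class of conformally compact Einstein manifolds}, Adv. Nonlinear Stud. 24 (2024).

\bibitem[CGQ20]{CGQ20} S.-Y. A. Chang, Y. Ge and J. Qing, \emph{Compactness of conformally compact Einstein 4-manifolds II}, Adv. Math. 373 (2020).

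\bibitem[CDLS05]{CDLS05} P. Chru\'sciel, E. Delay, J. Lee and D. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005).

\bibitem[DS26]{DS26} C. Dong and A. Song, \emph{On $3$-manifolds with small mass and $L^2$-curvature}, arXiv:2606.07864.

\bibitem[DJ10]{DJ10} S. Dutta and M. Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. 224 (2010).

\bibitem[FG85]{FG85} C. Fefferman and C. R. Graham, \emph{Conformal invariants}, Ast\'erisque, hors s\'erie (1985).

\bibitem[GL91]{GL91} C. R. Graham and J. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).

\bibitem[GH17]{GH17} M. Gursky and Q. Han, \emph{Non-existence of Poincar\'e--Einstein manifolds with prescribed conformal infinity}, Geom. Funct. Anal. 27 (2017).

\bibitem[HJ22]{HJ22} U. Hamenst\"adt and F. J\"ackel, \emph{Stability of Einstein metrics and effective hyperbolization in large Hempel distance}, preprint (2022).

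\bibitem[HP83]{HP83} S. Hawking and D. Page, \emph{Thermodynamics of black holes in anti-de Sitter space}, Comm. Math. Phys. 87 (1983).

\bibitem[Ili83]{Ili83} S. Ilias, \emph{Constantes explicites pour les in\'egalit\'es de Sobolev sur les vari\'et\'es riemanniennes compactes}, Ann. Inst. Fourier 33 (1983).

\bibitem[Ish95]{Ishii95} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. 38 (1995).

\bibitem[Kar77]{Kar77} H. Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. 30 (1977).

\bibitem[Kob87]{Kob87} O. Kobayashi, \emph{Scalar curvature of a metric with unit volume}, Math. Ann. 279 (1987).

\bibitem[Lee95]{Lee95} J. Lee, \emph{The spectrum of an asymptotically hyperbolic Einstein manifold}, Comm. Anal. Geom. 3 (1995).

\bibitem[Lee06]{Lee06} J. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. 183 (2006).

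\bibitem[Li18]{Li18} G. Li, \emph{On uniqueness of conformally compact Einstein metrics with homogeneous conformal infinity}, Adv. Math. 340 (2018).

\bibitem[LQS17]{LQS17} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[Lor26]{Lor26} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness}, arXiv:2610.18793.

\bibitem[MW23]{MW23} Y. Ma and B. Wang, \emph{Ricci curvature integrals, local functionals, and the Ricci flow}, Trans. Amer. Math. Soc. Ser. B 10 (2023).

\bibitem[MWYZ26]{MWYZ26} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.

\bibitem[McK70]{McK70} H. McKean, \emph{An upper bound to the spectrum of $\Delta$ on a manifold of negative curvature}, J. Differential Geom. 4 (1970).

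\bibitem[Oba71]{Oba71} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971).

\bibitem[Per02]{Per02} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Qin03]{Qing03} J. Qing, \emph{On the rigidity for conformally compact Einstein manifolds}, Int. Math. Res. Not. (2003).

\bibitem[Tru68]{Tru68} N. Trudinger, \emph{Remarks concerning the conformal deformation of Riemannian structures on compact manifolds}, Ann. Scuola Norm. Sup. Pisa 22 (1968).

\end{thebibliography}

\end{document}
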